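\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{rem}{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Qlb}{\overline{\mathbb Q}_\ell}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\ff}{\mathfrak f}
\newcommand{\IC}{\operatorname{IC}}
\newcommand{\add}{\operatorname{add}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\RG}{\operatorname{R\Gamma}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}

\begin{document}

\title[Kac--Moody multiple Dirichlet series]{Twisted sheaves and Kac--Moody multiple Dirichlet series}
\author{Claude}
\date{Autonomous unpublished manuscript}

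\begin{abstract}
Let $N$ be a prime power and $q\equiv1\bmod 2N$. A symmetrizable generalized Cartan matrix of size $r$ gives a multiple Dirichlet series $Z(s_1,\dots,s_r)$ over $\F_q(t)$, built from $N$-th order Gauss sums. It is expected to be meromorphic in the Tits cone. We show that $Z$ and all its twists are meromorphic in the region $\sum_i q^{-\Re s_i}<1$, which exhausts the dominant chamber as $q$ grows. The possible poles are described by the simple roots of the twisted dual group of Finkelberg and Lysenko.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $N$ be a prime power and $q\equiv1\bmod 2N$. Consider the Weyl group multiple Dirichlet series $Z(s_1,\dots,s_r)$ of degree $N$ over $\F_q(t)$ attached to a symmetrizable Kac--Moody root system, in the axiomatic form of \cite{DP,Sa}. Normalize it so that the functional equations are centered at $s=0$. We prove that $Z$ is meromorphic for $\sum_iq^{-\Re s_i}<1$, in particular for $\Re s_i>\log r/\log q$. This is Theorem~\ref{main}. It also treats twists, with a bound of Lindel\"of type in the conductor, and other choices of local factors. An application to sums of Gauss sums is among the examples that follow it.

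One expects such series to be meromorphic in the interior of the Tits cone. This is conjectured by Diaconu and Twiss \cite{DT} for star-shaped diagrams and $N=2$, and Whitehead \cite{Wh} states the expectation for all Kac--Moody root systems. The functional equations are known \cite{LZ,HL,SW}, so the essential problem is to cover the dominant chamber $\Re s_i>0$. For finite root systems, continuation follows from the functional equations by convexity \cite{BBF,CG}. Affine cases are treated in \cite{BuD,Wh}. For general root systems, convexity \cite{LZ} stops at a distance from the origin that does not decrease with $q$. For $N=2$ and star-shaped diagrams, homological stability \cite{BDPW,MPPRW} crosses the first pole of a closely related series when $q$ is large. Our region contains any given compact subset of the chamber once $q$ is large. Remark~\ref{limits} lists what is left open.

The method comes from the twisted Satake equivalence \cite{FL}. There, sheaves are twisted by an $N$-th root of a factorizable line bundle. Those living on the sublattice where the monodromy is trivial behave like untwisted sheaves, and they produce a dual group with simple roots $\delta_i\alpha_i$. We use the same twist on spaces of divisors on the line, where its trace function is the residue symbol. We enlarge the intersection cohomology sheaf defining $Z$ to a perverse sheaf $M$, and show that the added constituents come from the lattice spanned by the $\delta_i\alpha_i$. They therefore split off as ordinary zeta functions, which give the denominator of $Z$. The numerator is the trace of Frobenius on the cohomology of $M$. Modulo the prime dividing $N$ the twist disappears, and this cohomology becomes an exterior algebra. This gives the required cancellation.

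Several ingredients are due to others. The description of $Z$ by perverse sheaves is Sawin's \cite{Sa}. The passage from factorizable sheaves to bialgebras goes back to \cite{BFS}, and we redo in positive characteristic a part of the construction of Kapranov and Schechtman \cite{KS}. Such bialgebras were applied to arithmetic in \cite{ETW,SW,Ma}. Our $M$ is modelled on Lusztig's algebra with divided powers and its quantum Frobenius (\cite{Lu}, Chapter~35; see \cite{G} for related sheaves). Borel's structure theorem for Hopf algebras was brought to bear on homological stability by Randal-Williams \cite{RW}.

\section{Main result}

\subsection{Notations}
Let $N>1$ be a power of a prime $\ell$, and let $q\equiv1\bmod 2N$ be a prime power. Identify $\Qlb$ with $\C$. Choose a character $\chi$ of $\F_q^*$ of order $N$ and a nontrivial character $e$ of $\F_q$. A \emph{prime} is a monic irreducible $P\in\F_q[t]$. For monic $f$ put $|f|=q^{\deg f}$ and
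$$
\leg gf=\chi\Big(\prod_{f(z)=0}g(z)\Big),\qquad
G_b(f)=\sum_{g\bmod f}\leg gf^{b}e\big(\operatorname{res}(g/f)\big),
$$
where $\operatorname{res}$ is the coefficient of $t^{-1}$. Since $\chi(-1)=1$, the symbol is symmetric on monic polynomials. The sum $G_b(f)$ vanishes unless $f$ is squarefree, and $G_b(fg)=\leg fg^{2b}G_b(f)G_b(g)$ for coprime $f,g$.

Let $(a_{ij})$ be a generalized Cartan matrix of size $r$, and let $b_i$ be positive integers with $b_ia_{ij}=b_ja_{ji}$. Equip $\Lambda=\bigoplus\Z\alpha_i$ with the bilinear form $(\alpha_i,\alpha_j)=b_ia_{ij}$, and put $Q(\lambda)=(\lambda,\lambda)/2$. Let $\Lambda^+$ be the monoid spanned by the $\alpha_i$. For $\lambda=\sum n_i\alpha_i$ write $|\lambda|=\sum n_i$ and $x^\lambda=\prod x_i^{n_i}$, where $x_i=q^{-s_i}$.

Let $\delta_i$ be the denominator of $b_i/N$, and put $\Lambda^\sharp=\bigoplus\Z\,\delta_i\alpha_i$. In finite type the $\delta_i\alpha_i$ are the simple roots of the dual group in (\cite{FL}, Theorem~1). We have
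\begin{equation}\label{sharp}
Q(\lambda+\nu)\equiv Q(\lambda),\qquad(\lambda,\nu)\equiv0\pmod N\qquad(\lambda\in\Lambda,\ \nu\in\Lambda^\sharp).
\end{equation}
We assume $\delta_i>1$ for all $i$, so that no Gauss sum degenerates. Then $\omega_i=-q^{-1/2}G_{b_i}(t)$ has absolute value $1$. The Hasse--Davenport relation gives
\begin{equation}\label{HD}
G_{b_i}(P)\,|P|^{-1}=-\leg{P'}{P}^{b_i}\omega_i^{\deg P}|P|^{-1/2}.
\end{equation}

For power series, $A\ll B$ means that each coefficient of $A$ is bounded in absolute value by the corresponding coefficient of $B$. Put
$$
H=(1-x_1-\dots-x_r)^{-1}.
$$
Define $w_\nu$ by $\prod_\nu(1-x^\nu)^{w_\nu}=1-\sum_ix_i^{\delta_i}$. By Witt's formula, these are the graded dimensions of the free Lie algebra on generators of degrees $\delta_i\alpha_i$. So $w_\nu\ge0$, and $w_\nu=0$ outside $\Lambda^\sharp\cap\Lambda^+$.

\subsection{Twisted Euler products}
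A \emph{divisor} is a finite sum $D=\sum\lambda_PP$ over primes, with $\lambda_P\in\Lambda^+$. Equivalently, it is an $r$-tuple $(f_i)$ of monic polynomials. Put $\deg D=\sum\deg P\cdot\lambda_P$ and
$$
\langle D\rangle=\prod_P\leg{P'}P^{Q(\lambda_P)}\prod_{\{P,R\}}\leg PR^{(\lambda_P,\lambda_R)},
$$
the second product being over unordered pairs of distinct primes.

A \emph{twist} $\psi$ is a finite set $S$ of primes together with homomorphisms $\kappa_P:\Lambda/\Lambda^\sharp\to\Z/N$ for $P\in S$. Put $s=\sum_{P\in S}\deg P$. For $D$ disjoint from $S$ set
$$
\psi(D)=\prod_{P\in S}\prod_R\leg PR^{\kappa_P(\lambda_R)}.
$$
The usual twists $\prod_i\leg{m_i}{f_i}^{b_i}$, with $m_i$ monic, are of this form.

Let $\Phi$ be a family of local factors $\Phi_P=\sum_{\lambda\in\Lambda^+}c_P(\lambda)x^\lambda$ with $c_P(0)=1$. We call $\langle D\rangle\prod_Pc_P(\lambda_P)$ the \emph{function attached to} $\Phi$, and put
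$$
Z_\psi(\Phi)=\sum_{D\text{ disjoint from }S}\psi(D)\,\langle D\rangle\prod_Pc_P(\lambda_P)\;x^{\deg D}.
$$
By (\ref{sharp}), $\langle D\rangle$ and $\psi(D)$ depend only on the $\lambda_P$ modulo $\Lambda^\sharp$. So if $T$ is a power series with constant term $1$ and exponents in $\Lambda^\sharp$, then
\begin{equation}\label{split}
Z_\psi(T\Phi)=Z_\psi(\Phi)\prod_{P\notin S}T(x_1^{\deg P},\dots,x_r^{\deg P}).
\end{equation}

Call $\Phi$ \emph{$C$-admissible} if
$$
c_P(\alpha_i)=-\omega_i^{\deg P}|P|^{-1/2},\qquad|c_P(\lambda)|\le C^{|\lambda|}|P|^{-1}\quad\text{for }|\lambda|\ge2 .
$$
By (\ref{HD}), the first condition says that the leading coefficients of the series are Gauss sums. The second is a bound of Ramanujan type.

\subsection{Factorization}
For $\lambda=\sum n_i\alpha_i\in\Lambda^+$ let $\A^\lambda$ be the affine space of tuples $(f_i)$ of monic polynomials with $\deg f_i=n_i$. Its \emph{diagonal} is the line of divisors supported at one point. Let $V^\lambda$ be the open set where the $f_i$ are pairwise coprime, and $U^\lambda$ the open set where $\prod f_i$ is squarefree. The embeddings
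$$
U^\lambda\xrightarrow{\ j\ }V^\lambda\xrightarrow{\ j'\ }\A^\lambda
$$
are affine. All functors below are derived. Put
$$
\ff^\lambda=\prod_i\operatorname{disc}(f_i)^{b_i}\prod_{i<i'}\operatorname{Res}(f_i,f_{i'})^{(\alpha_i,\alpha_{i'})}.
$$
Let $\cL^\lambda$ be the perverse sheaf on $U^\lambda$ obtained as the tensor product of three factors:
\begin{itemize}
\item the Kummer sheaf $\cL_\chi(\ff^\lambda)$;
\item $\bigotimes_z\Qlb[1]$, where $z$ runs over the roots of $\prod f_i$, which is the sign local system shifted by $|\lambda|$;
\item the geometrically constant line with Frobenius $\prod_i(q^{-1/2}\omega_i)^{n_i}$.
\end{itemize}
It is pure of weight $0$. We use three perverse extensions of it,
$$
\IC^\lambda=(j'j)_{!*}\cL^\lambda,\qquad F^\lambda=j'_!j_*\cL^\lambda,\qquad M^\lambda=j'_{!*}j_*\cL^\lambda .
$$
So $M^\lambda$ is the image of $F^\lambda\to(j'j)_*\cL^\lambda$, and it contains $\IC^\lambda$.

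Let $K$ be one of $\IC$, $F$, $M$. It is invariant under translations of the line. The addition map $\A^\mu\times\A^\nu\to\A^{\mu+\nu}$ is \'etale on the set of disjoint pairs. On this set there are associative and commutative isomorphisms
\begin{equation}\label{fact}
\add^*K^{\mu+\nu}\cong(K^\mu\boxtimes K^\nu)\otimes\cL_\chi(\ff^{\mu+\nu}/\ff^\mu\ff^\nu).
\end{equation}
They exist for $\cL$ by construction, and pass to $K$ by the K\"unneth formula.

The Grothendieck ring of Frobenius modules has a basis $[a]$ indexed by eigenvalues. Let $K_0^\lambda$ be the stalk at the origin, and put $\Phi^K=\sum_\lambda[K^\lambda_0]\,x^\lambda$. The substitution $[a]\mapsto a^{\deg P}$ turns $\Phi^K$ into a family of local factors. The next lemma is proved in \cite{Sa} for $K=\IC$.

\begin{lem}\label{trace}
The trace function of $K$ is the function attached to $\Phi^K$. The same holds over every finite extension of $\F_q$.
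\end{lem}
\begin{proof}
Write $D=\sum\lambda_zz$ over $\overline\F_q$. By (\ref{fact}), the stalk at $D$ is the tensor product of $\bigotimes_zK_0^{\lambda_z}$ and the Kummer line of $\pm\prod_{\{z,z'\}}(z-z')^{(\lambda_z,\lambda_{z'})}$. The trace on this line is $\langle D\rangle$. Frobenius permutes cyclically the factors indexed by the roots of $P$. Its supertrace on their product is the supertrace of its $\deg P$-th power on $K_0^{\lambda_P}$.
\end{proof}

The series $Z$ of the introduction is $Z_\psi(\Phi^{\IC})$ for $S=\emptyset$. The sign local system is the quadratic character of the discriminant. So for $q\equiv1\bmod4$ this is the series of \cite{Sa}, up to a rescaling of the variables.

\begin{lem}\label{rankone}
We have $\Phi^F=1+\sum_i(\phi_i-1)$, where
$$
\phi_i=\big(1-[q^{-1/2}\omega_i]x_i\big)\,\frac{1-x_i^{\delta_i}}{1-[q^{-1}]x_i^{\delta_i}}.
$$
\end{lem}

This is proved in Section~\ref{sect_rank}. For a twist $\psi$, let $\A_S^\lambda\subset\A^\lambda$ be the affine open set of divisors disjoint from $S$. Let $\cL_\psi$ be the Kummer sheaf on it with trace function $\psi$. Write $h^n_\psi(\lambda)$ for the dimension of the geometric cohomology group $\mathrm H^n_c(\A_S^\lambda,M^\lambda\otimes\cL_\psi)$.

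\begin{prop}\label{betti}
For every integer $v\ge1$ we have $\sum_{\lambda,n}v^nh^n_\psi(\lambda)\,x^\lambda\ll H^{2v+s+1}$.
\end{prop}

As $v$ is arbitrary, this forces $n=o(|\lambda|)$ whenever $h^n_\psi(\lambda)\neq0$ and $\psi$ is fixed.

\subsection{Main result}

\begin{thm}\label{main}
There are integers $0\le m_\nu\le w_\nu$ such that the product $\cD=\prod_\nu(1-qx^\nu)^{m_\nu}$ has the following properties, for every twist $\psi$.

{\rm(i)} We have $\cD\cdot Z_\psi(\Phi^{\IC})\ll H^{2q+2s+1}$. In particular, $Z_\psi(\Phi^{\IC})$ continues meromorphically to the region $|x_1|+\dots+|x_r|<1$. Its poles there lie on the hypersurfaces $x^\nu=q^{-1}$ with $\nu\in\Lambda^\sharp\cap\Lambda^+$.

{\rm(ii)} The family $\Phi^{\IC}$ is admissible with a constant depending only on $r$. For each $C$ there is $\rho>0$, depending only on $r$ and $C$, with the following property. If $\Phi$ is $C$-admissible, then $\cD\cdot Z_\psi(\Phi)$ is holomorphic for $|x_i|<\rho$, and is bounded there by $4^{q+s+1}$.
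\end{thm}

The product $\cD$ converges absolutely for $\sum|x_i|<1$, because $\sum w_\nu|x^\nu|\le-\log(1-\sum|x_i|^{\delta_i})$. The factor $4^s$ in (ii) is the norm of $\prod_{P\in S}P$ raised to the power $\log4/\log q$.

\medskip\noindent{\bf Examples.}
\begin{itemize}
\item For $r=1$ one has $Z=(1-q^{1/2}\omega_1x_1)/(1-qx_1^{\delta_1})$ and $\cD=1-qx_1^{\delta_1}$.
\item Let $N\ge3$, $r\ge2$, $b_i=1$, and $a_{ij}=2-N$ for $i\ne j$. This matrix is indefinite unless $(N,r)$ is $(3,2)$, $(3,3)$ or $(4,2)$. Take the $1$-admissible factors $\Phi_P=1-\omega_1^{\deg P}|P|^{-1/2}\sum x_i$ and $S=\emptyset$. For $x_1=\dots=x_r=x$ the series becomes $\sum_fd_r(f)G_1(f)|f|^{-1}x^{\deg f}$, where $d_r$ is the $r$-fold divisor function. By (ii), it is meromorphic for $|x|<\rho$, with poles only where $x^{kN}=q^{-1}$ for some $k\ge1$. Cauchy's formula gives the following. For each $\theta>0$ and all $q>\rho^{-1/\theta}$,
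$$
\sum_{\deg f=d}d_r(f)\frac{G_1(f)}{|f|^{1/2}}=\sum_{1\le k\le1/N\theta}R_k(d)\,q^{(\frac12+\frac1{kN})d}+O\big(q^{(\frac12+\theta)d}\big)
$$
as $d\to\infty$. Here $R_k$ is a quasi-polynomial of period $kN$, possibly zero.
\end{itemize}

\begin{rem}\label{limits}
Theorem~\ref{main} is weaker than the expected statement in three ways. For fixed $q$ it does not reach the whole chamber. It requires $N$ to be a prime power, which is used only in Proposition~\ref{betti}. It does not determine the $m_\nu$, nor show that only real roots give poles. We also do not check whether the local factors of \cite{LZ} are admissible.
\end{rem}

\section{Cohomology of $M$}

\subsection{The untwisted case}
In this subsection we work over $\C$ in the classical topology, with coefficients in $\Bbbk=\F_\ell$. The divisors $\lambda^1z_1+\dots+\lambda^mz_m$, with distinct $z_a$ and prescribed nonzero $\lambda^a$, form a \emph{stratum} of $\A^\lambda$ of dimension $m$. Let $L\subset\C$ be the imaginary axis.

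\begin{lem}\label{hopf}
Let $\cM^\lambda$, $\lambda\in\Lambda^+$, be perverse sheaves on $\A^\lambda$, constructible with respect to the strata, with $\cM^0=\Bbbk$. Assume the following.
\begin{itemize}
\item[(a)] On disjoint pairs there are associative and commutative isomorphisms $\add^*\cM^{\mu+\nu}\cong\cM^\mu\boxtimes\cM^\nu$.
\item[(b)] $\cM^{n\alpha_i}$ is the direct image under $j$ of a shifted local system of rank one.
\item[(c)] For all other $\lambda$, the stalks of $\cM^\lambda$ on the diagonal lie in degrees $\le-2$.
\end{itemize}
Then for a set $S\subset L$ of $s$ points and an integer $v\ge1$,
$$
\sum_{\lambda,n}v^n\dim\mathrm H^n_c(\A^\lambda_S,\cM^\lambda)\,x^\lambda\ll H^{2v+s+1}.
$$
\end{lem}
\begin{proof}
For $Y\subset\C$ let $Y^{(\lambda)}$ be the set of divisors of degree $\lambda$ supported in $Y$. Put $\mathsf C(Y)=\bigoplus_\lambda\RG_c(Y^{(\lambda)},\cM^\lambda)$ and $B=\bigoplus B_\lambda=\mathsf C(L)$.

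For a real line $Y$, the space $Y^{(\lambda)}$ is a union of cells $\{y_1<\dots<y_m\}$, one for each ordered decomposition $\lambda=\lambda^1+\dots+\lambda^m$ into nonzero parts. On such a cell $\cM^\lambda$ has constant cohomology sheaves, in degrees $\le-m$. Hence its compactly supported cohomology on any locally closed union of cells lies in degrees $\le0$. Comparing cell by cell, we also see that $\mathsf C(J)\to\mathsf C(L)$ is an isomorphism for each open interval $J\subset L$.

\smallskip
1) \emph{$B$ lies in degree $0$.} Let $p:\A^\lambda\to\R^{(\lambda)}$ be induced by the real part. Over each cell, $p$ is a trivial fibration compatible with the strata. By (a), $p_!\cM^\lambda$ is constant on the cell $(\lambda^1,\dots,\lambda^m)$, with stalk $B_{\lambda^1}\otimes\dots\otimes B_{\lambda^m}$.

Argue by induction on $|\lambda|\ge1$. The cells with $m\ge2$ contribute to $\RG_c(\A^\lambda,\cM^\lambda)$ in degrees $\ge2$. The closed cell contributes $B_\lambda[-1]$. Now $\cM^\lambda$ is the external product of $\Bbbk[1]$ on $\C$ with a perverse sheaf on the affine space of centered divisors. By Artin vanishing, $\mathrm H^n_c(\A^\lambda,\cM^\lambda)=0$ for $n\le0$. The long exact sequence shows that $B_\lambda$ has no cohomology in negative degrees.

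\smallskip
2) \emph{$B$ is a bialgebra.} By 1), $p_!\cM^\lambda$ is a sheaf. Generization from the closed cell to the cell $(\mu,\nu)$ gives a map $\Delta:B_{\mu+\nu}\to B_\mu\otimes B_\nu$. By (a), all generization maps between adjacent cells have the form $\mathrm{id}\otimes\Delta\otimes\mathrm{id}$. So $\Delta$ is coassociative, and the cellular cochain complex of $p_!\cM$ is the reduced cobar complex of $B$. Writing $A$ for the graded dual algebra of $B$, we get
\begin{equation}\label{ext}
\bigoplus_\lambda\mathrm H^n_c(\A^\lambda,\cM^\lambda)=\operatorname{Ext}^n_A(\Bbbk,\Bbbk).
\end{equation}
The same holds for an open vertical half-plane in place of $\C$.

For disjoint intervals $J_1<J_2$ in $L$, extension by zero gives an associative product
$$
B\otimes B=\mathsf C(J_1\cup J_2)\to\mathsf C(L)=B.
$$
Apply extension by zero also to the horizontal strips $\R+J_1$ and $\R+J_2$. This gives a morphism of sheaves $\add_*(p_!\cM^\mu\boxtimes p_!\cM^\nu)\to p_!\cM^{\mu+\nu}$. It commutes with generization. Since the isomorphisms (a) are commutative, this says that the product is a morphism of coalgebras, for the ordinary tensor product coalgebra $B\otimes B$.

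\smallskip
3) \emph{$B$ is generated by the subbialgebras $B^i=\bigoplus_nB_{n\alpha_i}$.} Suppose $\lambda$ is not a multiple of any $\alpha_i$. By (c), the closed cell of $L^{(\lambda)}$ contributes only in negative degrees. So $B_\lambda$ is a quotient of $\mathrm H^0_c$ of the complement of that cell.

This complement is covered by open unions of cells $W_{\mu,\nu}$, with $\mu+\nu=\lambda$ and $\mu,\nu\ne0$. Here $W_{\mu,\nu}$ consists of the sums of a divisor of degree $\mu$ and a divisor of degree $\nu$ lying strictly above it. As $\mathrm H^{>0}_c$ vanishes on unions of cells, Mayer--Vietoris shows that the groups $\mathrm H^0_c(W_{\mu,\nu},\cM^\lambda)$ span $B_\lambda$. Each cell of $W_{\mu,\nu}$ meets $J_1^{(\mu)}\times J_2^{(\nu)}$ in a nonempty convex open set. So $\mathrm H^0_c(W_{\mu,\nu},\cM^\lambda)=B_\mu\otimes B_\nu$, and $B_\lambda$ is spanned by products.

\smallskip
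4) \emph{The dual algebra of $B^i$ is $\Bbbk[z]$, with $z$ of degree $\alpha_i$.} By (b), $\RG_c(\A^{n\alpha_i},\cM^{n\alpha_i})$ is dual to the cohomology of a sheaf extended by zero from $U^{n\alpha_i}$. By contraction to the origin, that cohomology is the stalk at the origin, which vanishes for $n\ge2$. By (\ref{ext}), the dual of $B^i$ has one generator and no relations.

\smallskip
5) \emph{$A$ is a polynomial algebra.} The products $B^{i_1}\otimes\dots\otimes B^{i_m}\to B$ are morphisms of coalgebras, and their images span $B$ by 3). By 4), their duals (the Feigin homomorphisms) embed $A$ into a product of polynomial rings. So $A$ is commutative and reduced.

Borel's theorem (\cite{MM}, Theorem~7.11) says that a connected graded commutative Hopf algebra of finite type over a perfect field is a tensor product of algebras on one generator. We apply it with the even grading $2|\lambda|$. Since $A$ is reduced, it is a polynomial algebra. Any minimal system of $\Lambda$-homogeneous generators is then algebraically independent. Let $p_\mu$ be the number of generators of degree $\mu$.

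By 3) and 4), $B$ is spanned by products of the lines $B_{n\alpha_i}$ in which consecutive indices $i$ are distinct. These products correspond to words in $r$ letters. So the Hilbert series $\prod(1-x^\mu)^{-p_\mu}$ of $B$ is $\ll H$. The algebra (\ref{ext}) is exterior, and its Poincar\'e series is
$$
\prod_\mu(1+vx^\mu)^{p_\mu}\ll\prod_\mu(1-x^\mu)^{-vp_\mu}\ll H^v .
$$

\smallskip
6) Decompose $\C\setminus S$ into two open half-planes and the $s+1$ intervals of $L\setminus S$. Stratify $\A_S^\lambda$ by the degrees of a divisor on these pieces. By (a) and the K\"unneth formula, the series in the lemma is $\ll H^v\cdot H^v\cdot H^{s+1}$.
\end{proof}

\subsection{Proof of Proposition~\ref{betti}}
We first pass to characteristic zero, and then reduce modulo $\ell$.

\subsubsection{}
Lift the $s$ roots of the primes in $S$ to the Witt ring $\mathcal W$ of $\overline\F_q$. Then $\cL^\lambda$ and $\cL_\psi$ are defined over $\mathcal W$. Consider the space of $|\lambda|$ distinct ordered points of $\A^1\setminus S$. It has a smooth projective compactification $Y$ over $\mathcal W$, with a relative normal crossings boundary and an equivariant map to $(\PP^1)^{|\lambda|}$. Namely, take the fibre over $S\cup\infty$ of the projection between Fulton--MacPherson spaces $\PP^1[|\lambda|+s+1]\to\PP^1[s+1]$ \cite{FM}.

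Let $\iota$ be the affine embedding $\A_S^\lambda\subset\prod\PP^{n_i}$. Consider the morphism
\begin{equation}\label{mor}
\iota_!(F^\lambda\otimes\cL_\psi)\to\iota_!((j'j)_*\cL^\lambda\otimes\cL_\psi),
\end{equation}
whose perverse image is $\iota_!(M^\lambda\otimes\cL_\psi)$. Each side is obtained from a sheaf on $Y$ by taking the direct image and then the invariants of $\prod S_{n_i}$. That sheaf is a shifted Kummer sheaf, extended by $*$ across some boundary components and then by $!$ across the others. \'Etale locally it is an external product of $*$- and $!$-extensions of Kummer sheaves on $\mathbb G_m$. So its formation commutes with passage to the special fibre, and it has no vanishing cycles.

It follows that the nearby cycles functor takes (\ref{mor}) on the generic fibre to (\ref{mor}) on the special fibre. Here we use that such a morphism is determined by its restriction to $U^\lambda$. This functor is exact on perverse sheaves (\cite{BBD}, 4.4.2), so it preserves images. By proper base change, the numbers $h^n_\psi(\lambda)$ may be computed over $\C$.

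\subsubsection{}
Over $\C$, the sheaves $\cL^\lambda$ and $\cL_\psi$ have natural forms over $\cO=\Z_\ell[\mu_N]$. The residue field of $\cO$ is $\Bbbk$. Since $N$ is a power of $\ell$, \emph{all our Kummer sheaves reduce canonically to the constant sheaf}.

Both $j_*\cL^\lambda_\cO$ and its reduction are perverse, as $j$ is affine. Let $M_\cO^\lambda$ be the intermediate extension of $j_*\cL_\cO^\lambda$ under $j'$. It is characterized by the following conditions on each stratum of dimension $m$ outside $V^\lambda$ (\cite{BBD}, 2.1.9): the $*$-restriction lies in degrees $<-m$, and the $!$-restriction lies in degrees $>-m$. Inverting $\ell$ gives back $M^\lambda$.

Put $\cM^\lambda=M_\cO^\lambda\otimes^L_\cO\Bbbk$. Reduction does not raise degrees, and lowers them by at most one. So $\cM^\lambda$ is perverse, and it satisfies (b) and (c) of Lemma~\ref{hopf}.

We check (a). Let $E_1$, $E_2$ be perfect complexes over $\cO$, with $E_1$ in degrees $\ge a$ and $E_2\otimes^L\Bbbk$ in degrees $\ge b$. Then $E_1\otimes^LE_2$ lies in degrees $\ge a+b$. Applying this to $!$-restrictions, we see that $M_\cO^\mu\boxtimes M_\cO^\nu$ satisfies the conditions that characterize the intermediate extension from $V^\mu\times V^\nu$. So (\ref{fact}) holds over $\cO$. Its reduction is (a).

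The complex $\RG_c(\A_S^\lambda,M_\cO^\lambda\otimes\cL_\psi)$ is perfect, and its reduction is $\RG_c(\A_S^\lambda,\cM^\lambda)$. Hence
$$
h_\psi^n(\lambda)\le\dim\mathrm H^n_c(\A_S^\lambda,\cM^\lambda).
$$
An orientation-preserving homeomorphism of $\C$ preserves the strata and the isomorphism class of $\cL_\cO^\lambda$, hence that of $\cM^\lambda$. So we may assume $S\subset L$. Proposition~\ref{betti} now follows from Lemma~\ref{hopf}. \qed

\section{Proof of Theorem~\ref{main}}

\subsection{Structure of $M$}
We work in the Grothendieck groups of mixed perverse sheaves on the $\A^\lambda$ over $\F_q$. A class is determined by its trace functions over all finite extensions (\cite{La}, 1.1.2). A \emph{constituent} of a class is a simple perverse sheaf occurring in it with nonzero coefficient. Write $\diag$ for the part of a class made of constituents supported in the diagonal.

Let $\cS^k$ be the perverse sheaf on the space $\A^k$ of monic polynomials of degree $k$ obtained by pushing forward $(\Qlb[1])^{\boxtimes k}$ from $(\A^1)^k$ and taking $S_k$-invariants. It is pure of weight $k$, and its trace function is the M\"obius function. For nonzero $\nu\in\Lambda^\sharp\cap\Lambda^+$ consider the finite maps
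$$
\add:\A^\mu\times\A^k\to\A^{\mu+k\nu},\qquad(D,f)\mapsto D+\nu\cdot\operatorname{div}f .
$$
For a system $K=(K^\mu)$ put
$$
(K\star\cS_\nu)^\lambda=\bigoplus_{\mu+k\nu=\lambda}\add_*(K^\mu\boxtimes\cS^k).
$$
This operation is invertible on classes. By (\ref{sharp}), if the trace function of $K$ is attached to $\Phi$, then that of $K\star\cS_\nu$ is attached to $(1-x^\nu)\Phi$. For a family $m=(m_\nu)$ of nonnegative integers, let $K\star\cS^{(m)}$ be the result of applying each $\star\,\cS_\nu$ exactly $m_\nu$ times.

Suppose that $K^0=\Qlb$ and that the constituents of $K$ are invariant under translations. For $\mu\neq0$ their supports then have dimension $\ge1$. The constituents of the direct image of a simple perverse sheaf under a finite map have supports of the same dimension as that sheaf. So only the terms with $k=0$, or with $\mu=0$ and $k=1$, contribute to the diagonal part. Therefore
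\begin{equation}\label{dg}
\diag(K\star\cS^{(m)})^\lambda=\diag K^\lambda+m_\lambda[\cS^1]\qquad(\lambda\ne0),
\end{equation}
where $\cS^1=\Qlb[1]$ is placed on the diagonal.

\begin{lem}\label{diagF}
The constituents of $F^\lambda$ that have positive weight and are supported in the diagonal add up to $w_\lambda[\cS^1]$.
\end{lem}
\begin{proof}
Define classes $E^\lambda$ by $[F]=E\star\cS^{(w)}$. By (\ref{dg}), it suffices to show that $E^\lambda$ has no constituent of positive weight.

The trace function of $E$ is attached to $\Phi^F/(1-\sum x_i^{\delta_i})$. By Lemma~\ref{rankone}, the nonconstant coefficients of this series involve only classes $[a]$ with $|a|\le q^{-1/2}$. So the trace of $E^\lambda$ at an $\F_{q^n}$-point having at least $m$ distinct roots is $O(q^{-nm/2})$, uniformly in $n$.

Suppose there are constituents of positive weight. Among their supports choose one, $X$, of maximal dimension $m$. Pass to a small dense smooth open subset of $X$. Its points have at least $m$ distinct roots, and the constituents of positive weight with other supports vanish on it. The constituents of weight $\le0$ have stalks in degrees $\le-m$ there, hence of weights $\le-m$. Those of positive weight with support $X$ are shifts of distinct irreducible local systems of weights $>-m$.

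Apply the bound on the trace to all powers of Frobenius at a closed point. It shows that the eigenvalues of weight $>-m$ cancel. So a nontrivial combination of distinct irreducible local systems has zero trace function, which is impossible.
\end{proof}

\begin{prop}\label{frob}
There are integers $0\le m_\nu\le w_\nu$ with $[M]=[\IC\star\,\cS^{(m)}]$. In particular $\Phi^M=T\,\Phi^{\IC}$, where $T=\prod_\nu(1-x^\nu)^{m_\nu}$.
\end{prop}
\begin{proof}
The sheaf $(j'j)_*\cL^\lambda$ has weights $\ge0$. Its weight $0$ subobject is geometrically semisimple (\cite{BBD}, 5.3.8) and has no subobject supported outside $U^\lambda$. So this subobject is $\IC^\lambda$. Hence $M^\lambda/\IC^\lambda$ has positive weights. It is also a quotient of $F^\lambda$. By Lemma~\ref{diagF},
$$
\diag M^\lambda=\diag\IC^\lambda+m_\lambda[\cS^1]\qquad\text{with }0\le m_\lambda\le w_\lambda .
$$

We prove the equality of classes by induction on $|\lambda|$. By induction, $\Phi^M$ and $T\Phi^{\IC}$ agree in degrees $\mu$ with $|\mu|<|\lambda|$. By Lemma~\ref{trace}, the two classes on $\A^\lambda$ then have the same trace functions outside the diagonal. So their difference equals its own diagonal part. That part vanishes by (\ref{dg}).
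\end{proof}

\subsection{Weights}

\begin{lem}\label{weights}
The eigenvalues of Frobenius on $\mathrm H^n_c(\A_S^\lambda,M^\lambda\otimes\cL_\psi)$ have absolute value $\le q^n$.
\end{lem}
\begin{proof}
By Proposition~\ref{frob}, each constituent of $M^\lambda$ is a constituent of a sheaf $\add_*(\IC^\mu\boxtimes\,\cS^{k_1}\boxtimes\dots\boxtimes\cS^{k_a})$. Such a sheaf is pure, hence geometrically semisimple. So the cohomology of any of its constituents is a subquotient of its own cohomology in the same degree. It is therefore enough to prove the bound for these sheaves.

The pull-back of $\cL_\psi$ under $\add$ is trivial along the factors $\A^{k_i}$, because the $\kappa_P$ vanish on $\Lambda^\sharp$. By the K\"unneth formula we may treat each factor separately.

The group $\mathrm H^n_c(\A_S^\mu,\IC^\mu\otimes\cL_\psi)$ vanishes for $n<0$ by Artin's theorem. By Deligne's theorem \cite{De}, it has weights $\le n\le2n$ for $n\ge0$. The cohomology of $\cS^k$ on the polynomials prime to $S$ is a summand of the $k$-th tensor power of $\mathrm H^*_c(\A^1\setminus S,\Qlb[1])$. The latter has weight $0$ in degree $0$ and weight $2$ in degree $1$.
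\end{proof}

The trace formula, Lemma~\ref{weights} and Proposition~\ref{betti} with $v=q$ give
$$
Z_\psi(\Phi^M)\ll H^{2q+s+1}.
$$
Write $T_P=T(x_1^{\deg P},\dots,x_r^{\deg P})$. Since $\prod_P(1-y^{\deg P})=1-qy$, we have $\prod_PT_P=\cD$. By (\ref{split}) and Proposition~\ref{frob},
$$
\cD\cdot Z_\psi(\Phi^{\IC})=Z_\psi(\Phi^M)\prod_{P\in S}T_P .
$$
Finally, $T_P\ll(1-\sum x_i^{\delta_i\deg P})^{-1}\ll H$. This proves (i).

\subsection{Change of local factors}
We first show that $\Phi^{\IC}$ is admissible. Let $\sigma_\lambda$ be the total dimension of the cohomology of $M_0^\lambda$, and put $\sigma=\sum\sigma_\lambda x^\lambda$. Stratify $\A^\lambda$ by the multiplicity $\mu$ of a divisor at the point $0$. By (\ref{fact}), the restriction of $M^\lambda$ to a stratum is $M_0^\mu\otimes M^{\lambda-\mu}\otimes\cL_\psi$, for a twist $\psi$ with $S=\{t\}$. The closed stratum is the origin. Proposition~\ref{betti} with $v=1$ and the long exact sequences give
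$$
\sigma\ll H^4+\sigma\,(H^4-1),\qquad\text{so}\qquad\sigma\ll H^4/(2-H^4).
$$
We have $\Phi^{\IC}=T^{-1}\Phi^M$ and $T^{-1}\ll H$. So $[\IC_0^\lambda]$ is a signed sum of at most $C_0^{|\lambda|}$ classes $[a]$, where $C_0$ depends only on $r$. For $|\lambda|\ge2$ the stalk $\IC_0^\lambda$ lies in degrees $\le-2$, so $|a|\le q^{-1}$. Thus $\Phi^{\IC}$ is $C_0$-admissible.

Now let $\Phi$ be $C$-admissible. Put $C_1=C+C_0+1$ and $\rho=1/(4rC_1)$. We can write
$$
\Phi_P=\Phi^{\IC}_P+\sum_{|\lambda|\ge2}\theta_P(\lambda)x^\lambda,\qquad|\theta_P(\lambda)|\le C_1^{|\lambda|}|P|^{-1}.
$$
For a divisor $D=\sum\lambda_PP$ disjoint from $S$, let $\psi_D$ be the twist obtained from $\psi$ by adding the primes $P$ of $D$, with $\kappa_P=(\lambda_P,\cdot)$. This is a twist by (\ref{sharp}). Expanding the product of the local factors, we get
$$
Z_\psi(\Phi)=\sum_D\psi(D)\,\langle D\rangle\,x^{\deg D}\prod_{\lambda_P\ne0}\theta_P(\lambda_P)\cdot Z_{\psi_D}(\Phi^{\IC}),
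$$
where each nonzero $\lambda_P$ satisfies $|\lambda_P|\ge2$.

For $|x_i|\le\rho$ we have $H(|x_1|,\dots,|x_r|)\le2$, and
$$
\sum_{|\lambda|\ge2}|\theta_P(\lambda)|\,\rho^{|\lambda|\deg P}\le2\,|P|^{-1}16^{-\deg P}.
$$
By (i), the series $\cD\cdot Z_\psi(\Phi)$ converges absolutely there and is bounded by
$$
2^{2q+1}4^s\prod_P\big(1+2\,|P|^{-1}4^{-\deg P}\big)\le2^{2q+1}4^s\exp(2/3)<4^{q+s+1}.
$$
This proves (ii).

\subsection{Rank one}\label{sect_rank}
It remains to prove Lemma~\ref{rankone}. If $\lambda$ is not a multiple of any $\alpha_i$, the origin lies outside $V^\lambda$, and $F_0^\lambda=0$. So fix $i$ and drop it from the notation.

By (\ref{HD}), the trace function of $\cL^{n\alpha}$ is $G_b(f)|f|^{-1}$. Put $\gamma_n=q^{-n}\sum_{\deg f=n}G_b(f)$. These sums are classical \cite{Ho}, and we recall their computation.

In $G_b(f)$ write a nonzero residue class as $cg$, with $c\in\F_q^*$ and $g$ monic of degree $k<n$. Then $\leg{cg}f^b=\chi^{bn}(c)\leg fg^b$. The additive character equals $e(c)$ if $k=n-1$, and $1$ otherwise. The sum over $f$ vanishes unless $g$ is a $\delta$-th power, in which case it equals $q^n\prod_{P|g}(1-|P|^{-1})$. Let $u_k$ be the sum of $\prod_{P|g}(1-|P|^{-1})$ over the monic $\delta$-th powers $g$ of degree $k$. Then
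$$
\sum_ku_kx^k=\frac{1-x^\delta}{1-qx^\delta},
$$
and for $n\ge1$
$$
\gamma_n=u_{n-1}\sum_c\chi^{bn}(c)e(c)+(u_0+\dots+u_{n-2})\sum_c\chi^{bn}(c).
$$
This equals $u_n$ for $n\equiv0\bmod\delta$. It equals $-q^{1/2}\omega\,u_{n-1}$ for $n\equiv1\bmod\delta$, and it vanishes otherwise. The same computation works over each finite extension of $\F_q$. Hence
$$
\sum_n[\RG_c(U^{n\alpha},\cL^{n\alpha})]\,x^n=\big(1-[q^{1/2}\omega]x\big)\,\frac{1-x^\delta}{1-[q]x^\delta}.
$$

The sheaf $F^{n\alpha}=j_*\cL^{n\alpha}$ is monodromic for the dilations of the line, which contract $\A^{n\alpha}$ to the origin. So $F_0^{n\alpha}=\RG(U^{n\alpha},\cL^{n\alpha})$. This is dual to $\RG_c$ of the Verdier dual of $\cL^{n\alpha}$. That dual is given by the same construction for $\chi^{-1}$, with $\omega$ replaced by $\omega^{-1}$. Making this replacement in the last formula and inverting all eigenvalues, we obtain $\phi_i$. This gives Lemma~\ref{rankone} and completes the proof of Theorem~\ref{main}. \qed

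\end{document}
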